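\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Wild behavior at every parameter of real-analytic families of diffeomorphisms: infinitely many sinks and fast growth of periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\II{\mathbb{I}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cW{{\mathcal W}}
\def\sC{{\mathsf C}}
\def\sG{{\mathsf G}}
\def\sI{{\mathsf I}}
\def\sK{{\mathsf K}}
\def\sT{{\mathsf T}}
\def\sY{{\mathsf Y}}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\del{\partial}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Per}{Per}

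\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\maketitle

\begin{abstract}
We consider real-analytic families of diffeomorphisms of a closed manifold of dimension at least three, with any finite number of parameters. We construct an open set of families in which, generically, every member of the family has infinitely many sinks and an arbitrarily fast growth of the number of periodic points. This answers in the negative the real-analytic versions of a conjecture of Pugh and Shub and of a problem of Arnold. The known counterexamples use perturbations with small support in the parameter, which do not exist in the analytic category. We replace them by a cancellation of errors with commutators, which works for all parameter values at once.
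\end{abstract}

{\footnotesize 2020 \emph{Mathematics Subject Classification}: 37C20; 37C35, 37D30, 37E10, 37G25.}

\section{Introduction}\label{sec:intro}

A non-hyperbolic map can carry an enormous amount of periodic behavior. Newhouse \cite{N} found open sets of surface diffeomorphisms in which a generic map has {\it infinitely many sinks}. Kaloshin \cite{K} showed that in such sets the number of periodic points generically exceeds any sequence given in advance, for infinitely many periods. This {\it fast growth} occurs although, by Artin and Mazur \cite{AM}, the growth is at most exponential for a dense set of maps.

A residual set may have measure zero, so these theorems do not say that such maps are met when parameters are chosen at random. Following Kolmogorov, a property is called {\it typical} if it holds at almost every parameter of a generic finite-parameter family. Pugh and Shub \cite{PS} conjectured that a typical diffeomorphism has finitely many attractors. Arnold \cite[Problem 1992-13]{Ar} asked for a proof that the growth of the number of periodic points is typically at most exponential.

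Berger disproved both statements for families which are finitely differentiable in the parameter. Using parablenders, a parametric version of the blenders of Bonatti and D\'iaz \cite{BD}, he built open sets of families in which a generic family has, at every parameter, infinitely many sinks \cite{B1,B2} or fast growth \cite{B3}. Asaoka \cite{As} proved that fast growth is typical in an open set of $C^\infty$ area-preserving surface diffeomorphisms, and that it is locally dense among individual real-analytic Hamiltonian ones. Berger, Crovisier and Pujals \cite{BCP} found open sets of $C^r$ local diffeomorphisms of surfaces, $r<\infty$, in which a generic family has infinitely many sinks for an open and dense set of parameters. Recently Mints and Turaev \cite{MT} showed that paratangencies of arbitrarily high order are dense among the families which meet a Newhouse domain. For $r\leq\infty$ they deduce, in the sectionally dissipative case, the density of families with infinitely many sinks on some open set of parameters.

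For real-analytic families the questions have remained open; see the introductions of \cite{B3} and \cite{BCP}. The reason is easy to see. A parablender gives, at each parameter value, a tangency which unfolds with a delay of finite order. One then freezes it on a tiny set of parameters with a bump function, and uses another tangency on the next tiny set. In an analytic family a tangency cannot be frozen on a small set only. The usual passage from smooth to analytic perturbations \cite{BT,GTS} restores finitely many equalities, whereas here a whole function of the parameter must vanish.

In this paper we show that the wild behavior survives in the analytic category. Precise definitions are given in Section~\ref{sec:main}.

\medskip

{\bf Main Result}:
{\it Let $M$ be a closed real-analytic manifold of dimension at least $3$, and let $k\geq1$. There is a non-empty open set $\cW$ of real-analytic families $(f_a)_{a\in[-1,1]^k}$ of diffeomorphisms of $M$ in which a generic family has, at every parameter $a$, infinitely many sinks (Theorem~\ref{thm:sinks}) and an arbitrarily fast growth of the number of hyperbolic periodic points (Theorem~\ref{thm:growth}).}

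\medskip

We also prove that a homoclinic tangency, or a circle of periodic points, which persists along the entire family occurs densely in $\cW$ (Theorem~\ref{thm:degenerate}).

Let us describe the proof. Its central idea comes from the work of Asaoka, Shinohara and Turaev \cite{AST} on semigroups of interval maps. They make a return map closer and closer to the identity by an induction in which the error of one composition is cancelled by further compositions. The inverse maps are not at their disposal. They overcome this with a commutator, whose effect is quadratic and outweighs the errors that accumulate linearly. At the end a small perturbation makes the return map equal to the identity on an interval, and Kaloshin's argument gives fast growth.

We carry out such an induction for circle maps which depend holomorphically on the parameter. They describe the central dynamics over a horseshoe. The error is now a function on a complex neighborhood of $[-1,1]^k\times S^1$, and the family may not be perturbed during the induction. So we first write down a long composition that contains many blocks, each close to the identity, and compute its error. Then we cancel this error by {\it changing only the order} of the factors in some blocks. The errors of the factors stay the same to first order, and each change contributes a known Lie bracket. One step reduces the error from $\eps$ to $\eps^{6/5}$, with a summable loss of domain. The result is an orbit segment of length $\ell$ which closes up, for all parameters at once, with an error smaller than any power of $1/\ell$. An analytic perturbation can be concentrated at one point of this segment at a cost which is only a power of $\ell$. This is enough to remove the error exactly.

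Several ingredients have their own history. Iterated commutators in groups of analytic maps close to the identity were used by Ghys \cite{Gh} and by Loray and Rebelo \cite{LR}. Refining a net of group elements by commutators is the principle of the Solovay--Kitaev algorithm \cite{DN}, from which we borrow the word ``gate''. A version of that algorithm without inverses, for unitary groups and by a different cancellation, is due to Bouland and Giurgica-Tiron \cite{BG}. Circle fibers over a hyperbolic set were used to obtain fast growth in \cite{B3}.

Let us comment on the scope of the result. We use the standard inductive limit topology of analytic maps, as in \cite{BCP}. It does not have the Baire property. Therefore we prove that our $G_\delta$ set is dense, and also that it is residual in suitable Banach spaces of analytic perturbations. We do not prove that it is residual for the supremum norm on a prescribed complex neighborhood. Next, $\cW$ is an open set of families, as in the theorems of \cite{B1,B2,B3}. Berger conjectures in \cite{B3} that one can even take all families with values in a fixed open set of diffeomorphisms, and the question in \cite{BCP} is posed in that form too. We do not prove this stronger form.

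\section{Main results}\label{sec:main}

\subsection{The space of analytic families}

Fix $k\geq1$, put $\II=[-1,1]^k$, and let $d=\dim M\geq3$. We regard $M$ as an analytic submanifold of some $\RR^N$ \cite{Gr}, and denote by $\Pi$ the normal projection of a tubular neighborhood onto $M$. A map is called holomorphic on a compact set if it is holomorphic near this set, and {\it real} if it takes real values at real points. All the data below are real. Solutions of equations with real data will be real by uniqueness, and we shall not repeat this.

Let $\cF$ be the set of analytic maps $f:\II\times M\to M$ such that every $f_a=f(a,\cdot)$ is a diffeomorphism. For a relatively compact complex neighborhood $\Omega$ of $\II\times M$, let $\cA(\Omega)$ be the Banach space of real bounded holomorphic maps $\Omega\to\CC^N$. A subset of $\cF$ is {\it open} if its trace on each $\cF\cap\cA(\Omega)$ is open.

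We say that a property is {\it generic} in an open set $\cW\subset\cF$ if it holds on a countable intersection $\cG$ of open sets which satisfies the following condition. For each $f\in\cW$ there is a Banach space $X$, continuously included in some $\cA(\Omega)$ and containing all polynomial maps, such that $\Pi(f+\Psi)\in\cG$ for a residual set of $\Psi$ in the unit ball of $X$. In particular, $\cG\cap\cW$ is a dense $G_\delta$ subset of $\cW$.

\subsection{The model}\label{sec:model}

For $\rho>0$ put
\[
E_\rho=\{(\cos\alpha_1,\dots,\cos\alpha_k):|\im\alpha_i|\leq\rho\},\qquad
D_\rho=E_\rho\times\{x\in\CC/2\pi\ZZ:|\im x|\leq\rho\},
\]
and let $\|\cdot\|_\rho$ be the supremum norm on $D_\rho$. Let $V_n$ be the real span of the functions
\[
T_{n_1}(a_1)\cdots T_{n_k}(a_k)\cos jx,\qquad T_{n_1}(a_1)\cdots T_{n_k}(a_k)\sin jx\qquad(0\leq n_i,j\leq n),
\]
where $T_n$ is the Chebyshev polynomial. We write $e^v$ for the time-one map of the vector field $v(a,x)\del_x$. Such maps are always composed with $a$ fixed.

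Choose an analytic map $(w,s):M\to\CC\times\RR^{d-2}$ which sends some open set diffeomorphically onto $\{|w|<200,\ |s|<2\}$. There we write $w=ue^{ix}$ and use the coordinates $y=(u,x,s)$ and $z=(x,s)$, with the maximum norm. Let $v^1,\dots,v^J$ be a basis of $V_5$ together with its negatives, and let $v^0=0$. Take distinct numbers $u^0,\dots,u^J,u^*,u^P,u^Q$ in $(1,2)$ and distinct points $s^0=0,s^1,\dots,s^J,s^K,s^P,s^Q$ in $(-1,1)^{d-2}$. For small $\theta\leq10^{-3}$ we define boxes, and a map $F_\lambda$ on them, as follows:
\[
\begin{array}{l|l}
\text{box}&F_\lambda(u,x,s)\\ \hline
H_i:\ |u-u^i|\leq\theta,\ |s|\leq1&\big(\frac32+\frac{u-u^i}\theta,\ e^{\lambda v^i}(x),\ s^i+\theta s\big)\\[2pt]
H_*:\ |u-u^*|\leq\theta,\ |s|\leq1&\big(100+\frac{u-u^*}\theta,\ x,\ \theta s\big)\\[2pt]
\cK:\ |u-100|\leq\theta,\ |s|\leq1&\big(\frac32+\frac{u-100}\theta,\ x,\ s^K+\theta s\big)\\[2pt]
\cP:\ |u-u^P|\leq\theta,\ |z|\leq1&\big(u^P+\frac{u-u^P}\theta,\ \theta^2x,\ s^P+\theta^2(s-s^P)\big)\\[2pt]
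\cQ:\ |u-u^Q|\leq\theta,\ |z|\leq\theta&\big(u^P+x+(u-u^Q)^2,\ u^Q-u,\ s^Q+s\big).
\end{array}
\]
We fix $\theta$ so small that the boxes are disjoint, all of them except $\cK$ lie in $\{1<u<2\}$, and their images are disjoint and lie in $\{|s|<1-\theta\}$. Put $\cH=H_0\cup\dots\cup H_J\cup H_*$. Thus $\cH\cup\cK$ carries a horseshoe with circle fibers, $\cP$ contains a strongly dissipative saddle, and $\cQ$ contains a fold.

For a box $B$ let $B_r=\{\re y\in B,\ |\im y|\leq r\}$. For $0<\rho\leq r$ put
\[
\cK_{r,\rho}=\cK_r\cap\{|\im x|\leq\rho\},\qquad
\cO(r,\rho)=E_\rho\times(\cH_r\cup\cK_{r,\rho}\cup\cP_{4r}\cup\cQ_r).
\]
Fix small constants $r_0,\eta>0$. We call $f\in\cF$ {\it adapted} on $\cO(r,\rho)$, where $r\leq r_0$, if it is holomorphic there and its $C^2$-distance from $F_0$ on this set, in the variables $(a,y)$, is less than $\eta$. If $r_0$ and $\eta$ are small, an adapted family has the following properties.
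\begin{description}
\item[(A1)] On $\cH_r\cup\cK_{r,\rho}$, the norms of $Df_a-\diag(\theta^{-1},1,\theta,\dots,\theta)$ and of $D^2f_a$ are less than $10^{-3}$.
\item[(A2)] There is a saddle $P_a$ in $\cP_{4r}$. Its local unstable and stable manifolds are holomorphic graphs $z=\gamma_a(\bar u)$ and $u=\omega_a(z)$, defined for $\re\bar u\in[1,2]$, $|\re z|\leq1$ and $|\im\bar u|,|\im z|\leq4r$. The first two derivatives of $\gamma_a,\omega_a$ are less than $10^{-4}$. For such $\bar u,z$ there is a unique orbit which makes $n$ steps in $\cP_{4r}$, from a point $(U_n(\bar u,z),z)$ to a point $(\bar u,W_n(\bar u,z))$. We have $U_n\to\omega_a(z)$ and $W_n\to\gamma_a(\bar u)$ uniformly. Finally, $\|\Lambda^2Df_a\|\leq\frac12$ on $\cP$.
\item[(A3)] On $\cQ_r$, the function $\Delta_a(y)=u(f_a(y))-\omega_a(z(f_a(y)))$ is within $10^{-3}$ of $x+(u-u^Q)^2$ in the $C^2$-norm.
\end{description}
Property (A2) is the usual theory of the cross map $(\bar u,z)\mapsto(u,\bar z)$ of a saddle. This map is real and all its first derivatives, including those in $a$, are $O(\theta)$. Hence it is a contraction of the above complex domain into itself, however small $r$ is.

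\subsection{The open subset $\cW$}

A {\it strand} of length $\ell$ over $D_\rho$ is an orbit segment $y_0,\dots,y_\ell$ of $f_a$ which depends holomorphically on $(a,x)\in D_\rho$. We require the $x$-coordinate of each $y_t$ to have degree one in $x$. The {\it central map} $g(a,x)$ of the strand is the $x$-coordinate of $y_\ell$. The strand is {\it normalized} if the $x$-coordinate of $y_0$ equals $x$.

Throughout the paper, a small number $\eps>0$ comes with the notation
\[
L=\log(1/\eps),\qquad\tau=e^{-\sqrt L}.
\]
Let $f$ be adapted on $\cO(r,\rho+2/L)$. A strand over $D_\rho$ is {\it regular} if $|\del_xy_t-(0,1,0)|<\frac1{10}-\frac1L$ for all $t$, and if for $t<\ell$ the closed ball of radius $1/L$ about $y_t$ lies in the interior of $\cH_r\cup\cK_{r,\rho+2/L}$. A {\it section} is a holomorphic family of points $\sigma(a,x)$, defined on $D_{\rho+2/L}$, whose $x$-coordinate equals $x$. A point $y$ is {\it $\delta$-close to $\sigma$} if $|y-\sigma(a,x(y))|<\delta$. A {\it gate} is a normalized regular strand of length at least $L$ whose two ends are everywhere $\eps^2$-close to $\sigma$.

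A {\it $(\rho,\eps)$-system} for $f$ consists of a section and of finitely many strands over $D_\rho$, of the following three kinds.
\begin{description}
\item[Generating gates] These gates stay in $\cH_r$. For every $v\in V_5$ with $\|v\|_1\leq\tau$, one of them has $\|g-e^v\|_\rho<\eps$.
\item[Marked gate] This gate $\sK$ visits $\cK_r$ exactly once. Its $x$-coordinate at that moment and its central map are both within $\eps$ of $x$.
\item[Almost tangency] This is a regular strand $\sT$ which avoids $\cK_r$ and satisfies $z(y_0)=\gamma_a(u(y_0))+(x,0)$. At a marked time $t_*\leq\ell-2L$ it is $\eps^2$-close to $\sigma$, and its $x$-coordinate is within $\eps$ of $x$. The closed ball of radius $1/L$ about $y_\ell(a,0)$ lies in the interior of $\cQ_r$. At this point $|\Delta_a|<\eps$ and $|d\Delta_a(p)|<\eps$, where $p$ is the tangent vector to $f_a^\ell(\text{graph }\gamma_a)$ with $u$-component $1$.
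\end{description}
All inequalities in this definition are strict. The {\it length} of a system is the greatest length of its strands. A $(\rho,\eps)$-system restricts to a $(\rho',\eps)$-system for $0<\rho'<\rho$.

We call $f$ {\it $\rho$-controllable} (for a given $r$) if for some $\rho^*>\rho$ it has $(\rho^*,\eps)$-systems with arbitrarily small $\eps$. Let $\cW$ be the set of families which are $\rho$-controllable for some $r$ and some $\rho>0$.

\begin{prop}\label{prop:open}
The set $\cW$ is non-empty and open in $\cF$.
\end{prop}

\subsection{Sinks and periodic points at every parameter}

Let $\Per_n(f_a)$ be the set of hyperbolic periodic points of $f_a$ of least period $n$.

\begin{thm}\label{thm:sinks}
For a generic $f\in\cW$, the map $f_a$ has infinitely many sinks for every $a\in\II$.
\end{thm}

\begin{thm}\label{thm:growth}
Let $(\nu_n)$ be any sequence of positive integers. For a generic $f\in\cW$ and every $a\in\II$,
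\[
\limsup_{n\to\infty}\frac{\#\Per_n(f_a)}{\nu_n}=\infty.
\]
\end{thm}

The proof shows that the conjunction of these two properties is generic too. They are obtained by unfolding the following degeneracies of infinite codimension.

\begin{thm}\label{thm:degenerate}
Each of the following properties is dense in $\cW$:
\begin{enumerate}
\item for every $a\in\II$, the map $f_a$ has an analytic circle of periodic points;
\item for every $a\in\II$, the saddle $P_a$ has a quadratic homoclinic tangency.
\end{enumerate}
\end{thm}

\subsection{Organization of this paper}

Section~\ref{sec:cancel} deals only with circle maps and contains the cancellation argument. Section~\ref{sec:gluing} shows how to concatenate strands. In Section~\ref{sec:accurate} we combine these tools to improve the accuracy of a system indefinitely. In Section~\ref{sec:closing} we state a closing proposition, derive the three theorems from it, and prove its part on periodic points. Its part on tangencies and sinks is proved in Section~\ref{sec:sinks}. Proposition~\ref{prop:open} is proved in Section~\ref{sec:example}.

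\section{Cancellation of errors}\label{sec:cancel}

In this section a {\it map} is a real holomorphic family $x\mapsto x+p(a,x)$, with $p$ defined on some $D_\rho$. The {\it partial compositions} of a word $g_1,\dots,g_n$ are the maps $g_j\circ\dots\circ g_1$. We write $O^*(\beta)$ for a quantity bounded by $L^C\beta$, where $C$ depends only on $k$. The number $\eps$ is always sufficiently small. Note that $\tau$ is smaller than every power of $1/L$ and larger than every positive power of $\eps$.

Our goal is the following statement. Inaccurate maps can be combined to give a result which is more accurate than any of them.

\begin{prop}\label{prop:cancel}
Let $3/L\leq\rho\leq\frac12$. Let $\Gamma$ be a set of maps on $D_\rho$ such that every $e^v$ with $v\in V_5$, $\|v\|_1\leq\tau$, is within $\eps$ of a member of $\Gamma$. Then for every map $\Phi$ with $\|\Phi-\id\|_\rho\leq\eps^{0.95}$ there are $g_1,\dots,g_n\in\Gamma$, with $n\leq\exp(L^{3/4})$, such that
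\[
\|g_n\circ\dots\circ g_1-\Phi\|_{\rho-2/L}\leq\eps^{5/4}.
\]
On $D_{\rho-2/L}$ all partial compositions are within $\tau^{1/3}$ of the identity.
\end{prop}

We put $[p,q]=p\,\del_xq-q\,\del_xp$, and use the following consequences of the Taylor formula and the Cauchy estimates.

\begin{rmk}\label{rmk:calc}
Let $\beta\leq\tau^{1/4}$. The hypotheses below are on $D_\rho$ and the conclusions on $D_{\rho-L^{-4}}$.

1. If $P=\id+p$ and $Q=\id+q$ with $|p|,|q|\leq\beta$, then $P$ and $Q$ are invertible, and
\[
Q\circ P-P\circ Q=[p,q]+O^*(\beta^3),\qquad
Q^{-1}\circ P^{-1}\circ Q\circ P=\id+[p,q]+O^*(\beta^3).
\]

2. If $\sum\|p_j\|_\rho\leq\beta$, then the composition of the maps $\id+p_j$ equals $\id+\sum p_j+O^*(\beta^2)$.

3. Suppose that all partial compositions of a word of length $n$ are within $\beta$ of the identity. The composition of any subword is a quotient of two partial compositions, so it is $2$-Lipschitz in $x$. Hence errors of size $\delta$ made at each step change the partial compositions by at most $2n\delta$, provided $n\delta\leq\tau^{1/4}$.
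\end{rmk}

\begin{lemma}\label{lemma:span}
Let $n\geq5$ and $0<\rho\leq1$. There are at most $Cn^{k+1}$ pairs $p_i,q_i\in V_n$, with $\|p_i\|_\rho,\|q_i\|_\rho\leq1$, such that every $v\in V_{2n-4}$ can be written as
\[
v=\sum_ic_i[p_i,q_i],\qquad0\leq c_i\leq C\|v\|_\rho.
\]
The constant $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Call $n_1+\dots+n_k+|j|$ the degree of the monomial $T_{n_1}(a_1)\cdots T_{n_k}(a_k)e^{ijx}$. A monomial of degree $m$ has norm at most $e^{m\rho}$, and its coefficient in $v$ is at most $2^ke^{-m\rho}\|v\|_\rho$. We have
\[
T_m=2T_{\lceil m/2\rceil}T_{\lfloor m/2\rfloor}-T_{\lceil m/2\rceil-\lfloor m/2\rfloor}T_0,\qquad
[e^{ij'x},e^{ij''x}]=i(j''-j')e^{ijx},
\]
where $j'=\lfloor j/2\rfloor-1$ and $j''=\lceil j/2\rceil+1$. So each monomial of $v$ is a combination, with bounded coefficients, of $2^k$ brackets of monomials from $V_n\otimes\CC$. In each bracket the two degrees add up to at most the original degree plus $2$. Now split these monomials into real and imaginary parts and normalize them. To make the coefficients non-negative, include $(q,p)$ together with each pair $(p,q)$.
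\end{proof}

The next lemma produces vector fields of high degree from exact flows of low degree, by words of length $\eps^{-o(1)}$.

\begin{lemma}\label{lemma:synthesis}
Let $0<\rho\leq\frac12$, and let $v\in V_{\lfloor L^2\rfloor}$ satisfy $\|v\|_\rho\leq\tau$. There is a word of at most $\exp(L^{2/3})$ maps $e^{v'}$, with $v'\in V_5$ and $\|v'\|_1\leq\tau$, whose composition is within $\sqrt\tau\,\|v\|_\rho$ of $\id+v$ on $D_\rho$. Its partial compositions are within $\sqrt\tau$ of the identity there.
\end{lemma}

\begin{proof}
Put $n_j=4+2^j$, so that $n_{j+1}=2n_j-4$. We stop at the first $j$ with $n_j\geq L^2$, which is $O(\log L)$. Put $\rho_j=\rho+L^{-3}-5jL^{-4}\geq\rho$. By Bernstein's inequality, the norms $\|\cdot\|_\rho$ and $\|\cdot\|_{\rho_0}$ differ on each $V_{n_j}$ by a factor at most $2$.

We claim that each $v\in V_{n_j}$ with $\|v\|_\rho\leq\tau$ has a word of at most $m_j$ letters such that, on $D_{\rho_j}$, the partial compositions are within $\beta_j$ of the identity and the composition is within $\beta_j\|v\|_\rho$ of $\id+v$. Here $\beta_j\geq\tau$ and
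\[
m_0=O(1),\quad\beta_0=O(\tau),\quad m_{j+1}=O^*(m_j/\tau),\quad\beta_{j+1}=O^*(\beta_j).
\]
These relations give $\beta_j\leq\tau\exp O(\log^2L)$ and $m_j\leq\exp O(\sqrt L\log L)$, so the claim implies the lemma.

For $j=0$ take $m_0$ copies of $e^{v/m_0}$; all the norms on $V_5$ are uniformly equivalent. Let now $v\in V_{n_{j+1}}$, and write $v=\sum c_i[p_i,q_i]$ as in Lemma~\ref{lemma:span}. Put $m=\lceil C/\tau\rceil$ and $t_i=\sqrt{c_i/m}\leq\tau$. Form the commutator of the words for $t_ip_i$ and $t_iq_i$. It is again a word in the allowed letters, because $(e^{v'})^{-1}=e^{-v'}$. By Remark~\ref{rmk:calc}, its composition is
\[
\id+\frac{c_i}m[p_i,q_i]+O^*\Big(\frac{c_i}m\beta_j\Big).
\]
Concatenate these commutators over $i$, and repeat the result $m$ times. By Remark~\ref{rmk:calc} again, the composition is $\id+v+O^*(\beta_j\|v\|_\rho)$, and the partial compositions are $\id+O^*(\beta_j)$.
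\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
Put $n=\lfloor L^2\rfloor$. Unless otherwise stated, norms are taken on $D_{\rho-L^{-3}}$; on $V_n$ this norm is equivalent to $\|\cdot\|_\rho$ up to a factor $2$. Let $\langle R\rangle\in V_n$ be the truncated Chebyshev--Fourier series of a function $R$. Then $\|\langle R\rangle\|=O^*(\|R\|)$.

Let $(p_i,q_i)$ be the pairs in $V_n$ given by Lemma~\ref{lemma:span}. Put $\beta_l=2^{-l}\eps^{0.45}$ for $0\leq l\leq l_*$, where $l_*<L$ is the first index with $\beta_l\leq\eps^{0.65}$. For each $(i,l)$ take the words of Lemma~\ref{lemma:synthesis} for $\beta_lp_i$ and $\beta_lq_i$, and the two inverse words. Replace every letter by a member of $\Gamma$ within $\eps$ of it. Denote the four compositions by $P,Q,\bar P,\bar Q$. By Remark~\ref{rmk:calc}, they are within $\eps^{0.99}$ of the exact ones.

A {\it block of type $(i,l)$} is one of the two compositions
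\[
\bar P\circ\bar Q\circ Q\circ P\quad(\text{off}),\qquad
\bar P\circ\bar Q\circ P\circ Q\quad(\text{on}).
\]
A block which is off equals $\id+O(\eps^{0.99})$. Form one word which contains $m$ blocks of each type, in any order. Here $m$ is the integer part of a large fixed power of $L$, to be chosen below. The length of this word is at most $\exp(L^{3/4})$. Whatever the states of the blocks, each block is $\id+O^*(\eps^{0.9})$, so all partial compositions are within $\tau^{1/3}$ of the identity.

Let $R$ be the difference between the composition of this word and $\Phi$. By Remark~\ref{rmk:calc}, switching on one block of type $(i,l)$ adds
\begin{equation}\label{eq:switch}
-\beta_l^2\big([p_i,q_i]+O(\tau^{1/3})\big)
\end{equation}
to $R$, regardless of the states of the other blocks. Indeed, $P-\id$ and $Q-\id$ equal $\beta_lp_i$ and $\beta_lq_i$ up to $\beta_l\sqrt\tau+\eps^{0.99}\leq2\beta_l\sqrt\tau$, and the maps before and after them in the word are $\eps^{0.4}$-close to the identity. Note that \eqref{eq:switch} can be much smaller than $\eps$.

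Start with all blocks off, so that $\|R\|\leq2\eps^{0.95}$. We treat $l=0,\dots,l_*$ in turn. Suppose that at the beginning of stage $l$
\begin{equation}\label{eq:stage}
C\|\langle R\rangle\|_\rho\leq m\beta_l^2,
\end{equation}
with $C$ as in Lemma~\ref{lemma:span}. This holds for $l=0$. Write $\langle R\rangle=\sum c_i[p_i,q_i]$, and for each $i$ switch on $\lfloor c_i/\beta_l^2\rfloor\leq m$ blocks of type $(i,l)$. By \eqref{eq:switch}, the new $\langle R\rangle$ is $O^*(\beta_l^2(1+m\tau^{1/3}))$, where the implied power of $L$ does not depend on $m$. So \eqref{eq:stage} holds with $\beta_{l+1}=\beta_l/2$ if the power defining $m$ is large enough.

After the last stage $\|\langle R\rangle\|\leq m\eps^{1.3}$, and $\|R\|\leq1$. The remaining terms of the series of $R$ have degree greater than $n$. Hence $\|R-\langle R\rangle\|_{\rho-2/L}=O^*(e^{-3L/2})$, and the proposition follows.
\end{proof}

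\section{Gluing lemmas}\label{sec:gluing}

An adapted family is not a skew product, and its central foliation need not be analytic. Therefore we work directly with finite orbit segments. In this section $f$ is adapted.

\begin{lemma}\label{lemma:slide}
Let $y_0,\dots,y_\ell$ be an orbit of $f_a$, and suppose that (A1) holds on the ball of radius $\delta$ about $y_t$ for $t<\ell$.
\begin{enumerate}
\item Fix a holomorphic graph $z=z(u)$ through $y_0$, over a disc of radius $\delta$, whose first two derivatives are at most $\frac1{10}$. For $|\xi|\leq\delta$ there is a unique orbit $y'_t$ which starts on this graph and satisfies $u(y'_\ell)=u(y_\ell)+\xi$ and $|y'_t-y_t|\leq4^{t-\ell}|\xi|$. The points $y'_\ell$ form a graph with the same bounds.
\item For $\zeta\in\CC^{d-2}$ with $|\zeta|\leq\delta$ there is a unique orbit $y'_t$ with the same final values of $u$ and $x$, with $s(y'_0)=s(y_0)+\zeta$ and $|y'_t-y_t|\leq4^{-t}|\zeta|$. The points $y'_0$ form a graph over $s$ of slope at most $\frac1{10}$.
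\end{enumerate}
These orbits depend holomorphically on all the data.
\end{lemma}

\begin{proof}
This is the graph transform. By (A1), $f_a$ expands a graph of the first kind through $y_t$ by a factor greater than $4$, and the image contains a graph of the same kind through $y_{t+1}$. For the second part, pull back the plane through $y_\ell$ on which $u$ and $x$ are constant. The $(u,x)$-block of $Df_a$ has an inverse of norm at most $1.01$, and the other blocks have norm at most $2\cdot10^{-3}$. So the preimage of a graph over $s$ of slope at most $\frac1{10}$ contains another such graph, on which $f_a$ contracts by a factor greater than $4$.
\end{proof}

We call these operations the {\it $u$-slide by $\xi$} and the {\it $s$-slide by $\zeta$}. For $u$-slides we use the initial graph $z=\text{const}$. The exception is a strand which begins with $\sT$; there we use the translate of the graph of $\gamma_a$, so that the initial condition of $\sT$ is preserved. The same computation shows that slopes $p_t,p'_t$ of size at most $\frac1{10}$, transported along two nearby orbits, satisfy
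\begin{equation}\label{eq:slopes}
|p_{t+1}-p'_{t+1}|\leq\tfrac14\big(|p_t-p'_t|+|y_t-y'_t|\big).
\end{equation}

\begin{lemma}\label{lemma:glue}
Let $\sY_1,\dots,\sY_n$, with $n\leq\exp(L^{4/5})$, be strands over $D_{\rho}$ which satisfy the regularity conditions with $1/(2L)$ in place of $1/L$. Suppose that $\sY_2,\dots,\sY_n$ are normalized and of length at least $L$, and that the end of $\sY_i$ and the beginning of $\sY_{i+1}$ are $10\eps^2$-close to a section $\sigma$ for each $i<n$. Suppose that the partial compositions of the central maps $g_i$ are defined on $D_{\rho_1}$, $\rho_1\leq\rho$, and are within $\tau^{1/4}$ of the identity.

Then there is a strand $\sY_1*\dots*\sY_n$ over $D_{\rho_1-1/(4L)}$ whose $i$-th piece follows $\sY_i(a,x_i)$, where
\[
x_1=x,\qquad x_i=g_{i-1}\circ\dots\circ g_1(x)+O(\eps^{3/2}).
\]
A point of the $i$-th piece which is $j$ steps away from the nearest junction differs from the corresponding point of $\sY_i(a,x_i)$ by $O(4^{-j}\eps^2)$. The first point moves only along the initial graph, and the last point only in the $s$-direction.
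\end{lemma}

\begin{proof}
Let first $n=2$, and fix $(a,x)$. Consider the function
\begin{align*}
(\xi,x_2,\zeta)\mapsto{}&(\text{first point of the $s$-slide of $\sY_2(a,x_2)$ by $\zeta$})\\
&-(\text{last point of the $u$-slide of $\sY_1(a,x)$ by $\xi$}).
\end{align*}
At $(0,g_1(x),0)$ it is $O(\eps^2)$. By regularity and Lemma~\ref{lemma:slide}, its derivative at this point is within $\frac3{10}$ of $\diag(-1,1,\dots,1)$. By the Cauchy estimates, the derivative varies by $O^*(\eps)$ on the ball of radius $\eps$. So the function has a unique zero in this ball, at distance $O(\eps^2)$ from the center. The zero is holomorphic in $(a,x)$, and for it the two slides form one orbit.

In general we attach the strands one at a time. Each step moves the free end by $O(4^{-L}\eps^2)$, so the next mismatch is again $O(\eps^2)$, with the same constant. The displacements decay geometrically away from the junctions, and so their sums have the stated size. Finally $x_{i+1}=g_i(x_i)+O(\eps^2)$, and Remark~\ref{rmk:calc} gives the estimate of $x_i$.
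\end{proof}

We shall also need the linearized problem along a strand.

\begin{lemma}\label{lemma:linear}
Let $A_0,\dots,A_{\ell-1}$ be matrices within $2\cdot10^{-3}$ of $\diag(\theta^{-1},1,\theta,\dots,\theta)$. Suppose that $A_tv_t=v_{t+1}$ for some vectors $v_t$ within $\frac19$ of $(0,1,0)$.
\begin{enumerate}
\item Let $v_\ell=v_0$, and let $Z_0$ be within $10^{-2}$ of $(0,1,0)$. For any vectors $R_t$, the system
\[
e_{t+1}=A_te_t+R_t+\delta_{t0}\,\vphi Z_0,\qquad e_\ell=e_0,\quad x(e_0)=0,
\]
has a unique solution $(e,\vphi)$, where $\vphi\in\CC$ and $\delta_{t0}$ is the Kronecker symbol. It satisfies $|\vphi|,|e_t|\leq100\sum|R_t|$.
\item The system $e_{t+1}=A_te_t+R_t$ has a unique solution with given $z(e_0)$ and $u(e_\ell)$. It satisfies $|e_t|\leq100\big(|z(e_0)|+|u(e_\ell)|+\sum|R_t|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e_t=c_tv_t+h_t$ with $x(h_t)=0$, and let $R'_t$ be the whole inhomogeneous term. Projecting along $v_{t+1}$, we get a recursion for $h_t$ alone, whose matrix is within $3\cdot10^{-3}$ of $\diag(\theta^{-1},\theta,\dots,\theta)$. We solve it backward in $u$ and forward in $s$. Its periodic solution is unique and has $\sum|h_t|\leq2\sum|R'_t|$. The remaining equation is
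\[
c_{t+1}-c_t=\frac{x(A_th_t)+x(R'_t)}{x(v_{t+1})},\qquad\text{where }|x(A_th_t)|\leq2\cdot10^{-3}|h_t|.
\]
In the sum of the right-hand sides, the coefficient of $\vphi$ has modulus at least $0.8$, and the rest is at most $1.2\sum|R_t|$. So the condition $c_\ell=c_0=0$ determines $\vphi$, with $|\vphi|\leq2\sum|R_t|$. This proves the first part.

In the second part, $z(e_0)$ determines $c_0$ and $s(h_0)$. For a given $u(h_\ell)$ we get $\sum|h_t|\leq2(|s(h_0)|+|u(h_\ell)|+\sum|R_t|)$. Hence $c_\ell$ depends on $u(h_\ell)$ with a coefficient less than $10^{-2}$, and $u(h_\ell)$ is determined by $u(e_\ell)$. The bound follows.
\end{proof}

\section{Creation of accurate systems}\label{sec:accurate}

In this section the family is not perturbed. We show that one sufficiently accurate system generates all the others.

\begin{prop}\label{prop:improve}
For each $\rho_0>0$ there is $\eps_0>0$ with the following property. If $f$ has a $(\rho,\eps)$-system of length $\ell$, with $\rho\geq\rho_0$ and $\eps\leq\eps_0$, then it has a $(\rho-6/L,\eps^{6/5})$-system of length at most $\exp(L^{4/5})\,\ell$.
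\end{prop}

We first draw the consequences.

\begin{cor}\label{cor:systems}
\begin{enumerate}
\item Let $\rho^*>\rho>0$. If $f$ has a $(\rho^*,\eps)$-system and $\eps$ is small enough in terms of $\rho$ and $\rho^*$, then $f$ is $\rho$-controllable.
\item If $f$ is $\rho$-controllable, then for some $\rho^*>\rho$ it has $(\rho^*,\eps_j)$-systems of lengths $\ell_j\to\infty$ such that $\eps_j\ell_j^C\to0$ for every $C$.
\item If $f$ is $\rho$-controllable, and $f^j\in\cF$ converge to $f$ uniformly on a complex neighborhood of $\cO(r,\rho)$, then $f^j$ is $\rho$-controllable for large $j$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply the proposition repeatedly. Then $L_j=(6/5)^jL$, the total loss of width is $36/L$, and $\log\ell_j=O(L_j^{4/5})$. This gives the first two parts.

For the third, the neighborhood contains $\cO(r,\rho_2)$ in its interior for some $\rho_2>\rho$, and we may assume that $f$ has accurate systems over $D_{\rho_2}$. Fix $\rho_1\in(\rho,\rho_2)$ and one $(\rho_1,\eps)$-system of $f$, where $\eps$ is so small that the first part applies and $\rho_1+2/L<\rho_2$. Each orbit of a strand is determined by its initial graph and its final value of $u$. By Lemma~\ref{lemma:slide} this boundary value problem is non-degenerate, so the strands have continuations for $f^j$. A system is defined by finitely many strands and by strict inequalities on compact sets. Hence the continuations form a $(\rho_1,\eps)$-system for large $j$.
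\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Put $\eps'=\eps^{6/5}$ and $L'=6L/5$. A {\it correction} is a word in the generating gates given by Proposition~\ref{prop:cancel}, applied to their central maps. Below, the sign $\approx$ means equality up to $O(\eps^{5/4})$. Each time, the map $\Phi$ which a correction has to approximate is $\id+O^*(\eps)$ on $D_{\rho-2/L}$. The corrections are therefore valid on $D_{\rho-4/L}$, and the glued strands are defined over $D_{\rho-5/L}$.

{\it The new section.}
Let $\sI$ be a generating gate for $v=0$. Form $\sI*\sI$ and cut it at the junction into two strands $\sI_1$ and $\sI_2$. Normalize $\sI_2$ by a change of the variable $x$. Both strands are defined over $D_{\rho-1/L}$, and their central maps $g_1,g_2$ are $\id+O(\eps)$. Let $\sigma'(a,x)$ be the first point of $\sI_2(a,x)$. Then $\sI_2$ begins exactly on $\sigma'$, and $\sI_1$ ends exactly on $\sigma'$. The other two ends are $2\eps^2$-close to $\sigma$.

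Since $\sI$ has length at least $L$, Lemma~\ref{lemma:glue} shows that both ends of any glued strand $\sI_2*\dots*\sI_1$ are $O(4^{-L}\eps^2)$-close to $\sigma'$. In particular they are $\eps'^2$-close to it. The length of such a strand is at least $2L\geq L'$.

{\it The generating gates.}
Let $v\in V_5$ with $\|v\|_1\leq e^{-\sqrt{L'}}$, and let $\sG$ be an old gate whose central map $g$ is within $\eps$ of $e^v$. Take a correction $\sC$ whose composition $c$ satisfies $g_1\circ c\circ g\circ g_2\approx e^v$. The new gate is $\sI_2*\sG*\sC*\sI_1$. By compactness, finitely many such gates serve all $v$.

{\it The marked gate.}
Let $g$ be the central map of $\sK$, and let $h$ be its $x$-coordinate at the visit to $\cK_r$. Take corrections $\sC_1,\sC_2$ with
\[
h\circ c_1\circ g_2\approx\id,\qquad g_1\circ c_2\circ g\circ h^{-1}\approx\id.
\]
The new marked gate is $\sI_2*\sC_1*\sK*\sC_2*\sI_1$.

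{\it The almost tangency.}
Let $S(a,x,\xi)$ be the value of $\Delta_a$ at the last point of the $u$-slide of $\sT(a,x)$ by $\xi$. It is holomorphic and bounded for $|x|,|\xi|\leq1/(4L)$. At $x=\xi=0$ we have $|S|,|\del_\xi S|<\eps$. By (A3), regularity and Lemma~\ref{lemma:slide}, we also have there
\begin{equation}\label{eq:nondeg}
|\del_xS-1|\leq\tfrac12,\qquad|\del^2_\xi S-2|\leq\tfrac12.
\end{equation}
The other derivatives of bounded order are $O^*(1)$. Hence the equations $S=\del_\xi S=0$ have a holomorphic solution $x_0(a),\xi_0(a)=O^*(\eps)$. Replace $\sT$ by its $u$-slide by $\xi_0(a)$. The marked point moves by at most $\eps^3$. It remains $10\eps^2$-close to $\sigma$, because $\sigma$ is within $\eps^2$ of the first point of $\sI$, which is $2$-Lipschitz in $x$.

Cut $\sT$ at the marked time into $\sT_1$ and $\sT_2$, and normalize $\sT_2$. Let $h$ be the central map of $\sT_1$. Take corrections with
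\[
g_1\circ c_1\circ h\approx\id,\qquad c_2\circ g_2\approx h(\,\cdot+x_0(a)),
\]
and put $\sT'=\sT_1*\sC_1*(\sI*\sI)*\sC_2*\sT_2$, where $\sI*\sI$ is treated as one piece. Mark the middle of this piece. There $\sT'$ is $O(\eps^3)$-close to $\sigma'$, its $x$-coordinate is $\approx x$, and at least $3L\geq2L'$ steps remain. During its last $2L$ steps, $\sT'(a,0)$ is within $O(\eps^{5/4})$ of $\sT(a,x_0(a))$. By \eqref{eq:slopes}, the slopes at the last points differ by $O(\eps^{5/4}+4^{-2L})$. Therefore $|\Delta_a|<\eps'$ and $|d\Delta_a(p)|<\eps'$ at the end of $\sT'(a,0)$.

{\it Regularity and length.}
Every point of a new strand has the form $y_t(a,x')+O^*(\eps)$. Here $y_t$ is a point of an old strand, and $x'=x'(a,x)$ is holomorphic and within $\tau^{1/4}$ of $x$. By the Cauchy estimates, on $D_{\rho-6/L}$ its $x$-derivative differs from $\del_xy_t(a,x')$ by less than $L^{-2}$. Since $1/L-1/L'=1/(6L)$, the new strands are regular for $\eps'$, and the condition on the ball in $\cQ_r$ holds too. At the visit to $\cK_r$, the condition on $\im x$ holds because the $x$-coordinate is within $\eps'$ of $x$. Finally, each new strand consists of at most $2\exp(L^{3/4})+4$ pieces of length at most $\ell$.
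\end{proof}

\section{Creation of circles of periodic points}\label{sec:closing}

We first describe the analytic perturbations that we shall use.

{\it Cut-offs.}
Let $\phi$ be a smooth function with compact support in $\RR^N$. Its Gaussian means
\begin{equation}\label{eq:gauss}
\phi_n(y)=(n/\pi)^{N/2}\int e^{-n\sum(y_i-y'_i)^2}\phi(y')\,dy'
\end{equation}
are entire, and they are $O(e^{Cn})$ on bounded subsets of $\CC^N$. If $\phi$ is locally constant near a compact set, then $\phi_n-\phi=O(e^{-cn})$, with $c>0$, on a complex neighborhood of that set. This is immediate from \eqref{eq:gauss}, since the kernel has integral $1$ for complex $y$ too.

Take $n$ proportional to $\log\ell$. We obtain compact complex neighborhoods $M^+$ of $M$, and $B^+\subset M^+$ of each box $B$, with the following property. For $B=\cK$ or $\cQ$, and every large $\ell$, there is a real entire function $\chi_B$ such that
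\begin{equation}\label{eq:chi}
\begin{gathered}
|\chi_B|\leq\ell^{C}\ \text{on }M^+,\qquad|\chi_B-1|\leq\ell^{-2}\ \text{on }B^+,\\
|\chi_B|\leq\ell^{-2}\ \text{on }B_1^+\text{ for every other box }B_1.
\end{gathered}
\end{equation}

{\it Direction.}
We perturb $f$ to $\Pi(f+\psi Z)$, where $\psi(a,y)$ is a scalar function and $Z:M\to\RR^N$ is a fixed polynomial map. By the Weierstrass theorem we can choose $Z$ so that the derivative of $\Pi(F_0+\psi Z)$ in $\psi$, at $\psi=0$, is within $10^{-3}$ of $(0,1,0)$ on $\cK$ and of $(1,0,0)$ on $\cQ$. We take $r_0$ and $\eta$ so small that the same holds with $10^{-2}$ for adapted families on $\cO(r,\rho)$. We also require that $B_{4r_0}$ lies in the interior of $B^+$, and that $\Pi$ is holomorphic near $f(\cO(r,\rho))$.

{\it Extension.}
A function of the angle $x$ is singular on $\{w=0\}$. The next lemma removes this singularity. It also enlarges the domain of the function on all boxes other than $\cK$, which will be essential. We take the sets $B^+$ small enough for its proof, before $r_0$ is chosen.

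\begin{lemma}\label{lemma:extension}
There are complex neighborhoods $M_\rho\subset M^+$ of $M$, increasing with $\rho$ and containing $B^+$ for all $B\neq\cK$, and a real linear operator $\cE$ with the following property. Put
\[
\cO^+(\rho)=E_\rho\times\big(M_\rho\cup(\cK^+\cap\{|\im x|\leq\rho\})\big).
\]
If $\vphi$ is bounded and holomorphic in the interior of $D_\rho$, then $\cE\vphi$ is holomorphic in the interior of $\cO^+(\rho)$ and bounded by $C(\rho)\|\vphi\|_\rho$. Moreover,
\[
|\cE\vphi-\vphi(a,x)|\leq10^{-8}\|\vphi\|_\rho\ \text{ on }\cK^+\cap\{|\im x|<\rho\},\qquad
|\cE\vphi|\leq4\|\vphi\|_\rho\ \text{ on the other }B^+.
\]
\end{lemma}

\begin{proof}
Extend $w$ and $\bar w$ holomorphically to $M^+$, and put $q=w\bar w/100$. Let $e_0=1$. For $j>0$ put $b=j/2$ and
\[
e_j=\Big(\frac w{10}\Big)^j\,\frac{b^b}{\Gamma(b)}\int_0^1e^{-bqt}t^{b-1}dt.
\]
Define $e_{-j}$ in the same way with $\bar w$. These functions are holomorphic on $M^+$. We use three estimates, with $b=|j|/2$.

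Where $|w|,|\bar w|\leq3$, the inequality $\Gamma(b+1)\geq(b/e)^b$ gives $|e_j|\leq(0.09\,e^{1.09})^b\leq0.27^b$. This region contains $B^+$ for $B\neq\cK$.

Where $|\arg q|<\pi/3$, put $e^{ix}=w/\sqrt{w\bar w}$. Integrating along a ray, we have
\[
e_j=\frac{e^{ijx}}{\Gamma(b)}\int_0^{bq}e^{-t}t^{b-1}dt,\qquad\text{so}\qquad|e_j|\leq|e^{ijx}|(\cos\arg q)^{-b}.
\]
These two estimates show that $M_\rho=\{y\in M^+:|e_j|\leq e^{|j|\rho/2}\text{ for all }j\}$ is a neighborhood of $M$.

On $\cK^+$ we have $\re q\geq90$. The missing tail of the integral gives $|e^{-ijx}e_j-1|\leq4^be^{-45b}\leq e^{-20|j|}$.

For $\vphi=\sum\vphi_j(a)e^{ijx}$ we put $\cE\vphi=\sum\vphi_j(a)e_j$. Since $|\vphi_j|\leq e^{-|j|\rho}\|\vphi\|_\rho$, the lemma follows.
\end{proof}

We can now state the closing proposition.

\begin{prop}\label{prop:closing}
Let $f$ be $\rho$-controllable, and let $m\geq1$. For each of the following properties there are real holomorphic functions $\psi$, arbitrarily small on $\cO^+(\rho)$, such that $\tilde f=\Pi(f+\psi Z)$ has this property at every $a\in\II$.
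\begin{enumerate}
\item $\tilde f_a$ has an analytic circle of periodic points.
\item $\#\Per_n(\tilde f_a)\geq n\nu_n$ for some $n\geq m$.
\item The saddle $P_a$ of $\tilde f_a$ has a quadratic homoclinic tangency.
\item $\tilde f_a$ has a sink of least period at least $m$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:sinks}, \ref{thm:growth} and \ref{thm:degenerate} from Proposition~\ref{prop:closing}]
Theorem~\ref{thm:degenerate} is immediate. For each $m$ consider the set of families which have property 2 at every $a$, and the set of those which have property 4 at every $a$. These sets are $C^1$-open, because hyperbolic periodic points persist and $\II$ is compact. Let $\cG$ be their intersection over $m$. Its elements satisfy the conclusions of Theorems~\ref{thm:sinks} and \ref{thm:growth}. It remains to construct the space $X$ for a given $\rho_1$-controllable family $f$.

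Take $\rho_1>\rho_2>\dots>\rho_1/2$. Choose open sets $\Omega_1\Supset\Omega_2\Supset\cdots$, all containing a fixed complex neighborhood $\Omega$ of $\II\times M$, such that
\[
\cO(r,\rho_{j+1})\subset\Omega_j\subset\cO^+(\rho_j).
\]
We take $\Omega_1$ so small that $f$ is holomorphic on its closure and maps it into the domain of $\Pi$. Let $B_j$ be the closed unit ball of $\cA(\Omega_j)$. We choose $\delta_j>0$ inductively so that $\Pi(f+\Psi)$ is $\rho_{j+1}$-controllable for all $\Psi$ in
\[
K_j=\delta_1B_1+\dots+\delta_jB_j.
\]
This holds for $K_0=\{0\}$. By Montel's theorem $K_{j-1}$ is compact in $\cA(\Omega_j)$, so the third part of Corollary~\ref{cor:systems} provides $\delta_j$. We also take $\sum\delta_j$ so small that all the families below are defined and belong to $\cF$.

Let $X\subset\cA(\Omega)$ consist of the sums $\sum\Psi_j$ with $\Psi_j\in\cA(\Omega_j)$ and $\sum\|\Psi_j\|/\delta_j<\infty$. With the infimum of the last sum as the norm, it is a Banach space. The elements of $\bigcup K_j$ are dense in its unit ball.

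Let $\Psi\in K_{j-1}$ and $g=\Pi(f+\Psi)$. By Proposition~\ref{prop:closing}, $g$ is a limit in $\cA(\Omega_j)$ of families $\tilde g$ from any one of our open sets. We have $\tilde g=\Pi(f+\tilde\Psi)$ with $\tilde\Psi\to\Psi$ in $\cA(\Omega_j)$, hence in $X$. Indeed, let $f+\tilde\Psi$ be the sum of $\tilde g$ and the projection of $f+\Psi-g$ to the normal space of $M$ at $\tilde g$. So each of our open sets defines an open and dense subset of the unit ball of $X$, and Baire's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}, properties 1 and 2]
Take the systems given by the second part of Corollary~\ref{cor:systems}, and fix $\rho_1\in(\rho,\rho^*)$. Consider the marked gate of one of them, and let $\ell$ be its length. Constants in this proof do not depend on the system, and $\ell^C\eps\to0$ for every $C$.

The two ends of the marked gate differ by $O(\eps)$. Regard it as a cyclic sequence $y_t$, $t\in\ZZ/\ell\ZZ$, numbered so that $y_0$ is the point in $\cK_r$. Change the variable $x$ so that $x(y_0)=x$. On $D_{\rho_1}$ we get a periodic pseudo-orbit with one jump. This jump and its $x$-derivative are $O(\eps)$. Put $v_t=\del_xy_t$ and $A_t=Df_a(y_t)$, and change the matrix at the jump by $O(\eps)$ so that $A_tv_t=v_{t+1}$ for all $t$. Let $Z_0$ be the derivative of $\Pi(f+\psi Z)$ in $\psi$ at $y_0$. The first part of Lemma~\ref{lemma:linear} applies at each $(a,x)$, and its solution operator is holomorphic in $(a,x)$.

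Fix an integer $n\geq\ell\nu_\ell$ and a real number $\kappa$ with $|\kappa|e^{n\rho_1}\leq\eps$. We look for bounded holomorphic functions $e_t(a,x)$ and $\vphi(a,x)$ in the interior of $D_{\rho_1}$, with $x(e_0)=0$, such that
\begin{equation}\label{eq:closing}
\tilde y_{t+1}=\tilde f_a(\tilde y_t)+\delta_{t0}\,(0,\kappa\sin nx,0)\qquad(t\in\ZZ/\ell\ZZ),
\end{equation}
where $\tilde y_t=y_t+e_t$ and $\tilde f=\Pi(f+\chi_\cK\,\cE\vphi\,Z)$.

Write \eqref{eq:closing} as $e_{t+1}=A_te_t+R_t+\delta_{t0}\,\vphi Z_0$. The remainders $R_t$ depend holomorphically on $(e,\vphi)$ in the ball $|e_t|,|\vphi|<\beta$ of the Banach space of bounded holomorphic functions, for $\beta=O(\eps)$. There is no loss of domain here. At time $0$ the function $\cE\vphi$ is evaluated at a point whose angle is exactly $x$, and at the other times it is evaluated inside $\cH_r$. By \eqref{eq:chi} and Lemma~\ref{lemma:extension},
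\[
\sum_t|R_t|\leq C_1\eps+10^{-7}\beta+C(\ell\beta+\eps+\ell^{-1})\beta.
\]
Take $\beta=1000\,C_1\eps$. For large $\ell$, the solution operator of Lemma~\ref{lemma:linear} applied to $(R_t)$ sends the ball of radius $\beta$ into the ball of radius $\beta/4$. By the Cauchy estimates it is a contraction of the smaller ball. Its fixed point solves \eqref{eq:closing}. The function $\psi=\chi_\cK\,\cE\vphi$ is $O(\ell^C\eps)$ on $\cO^+(\rho)$, so it is as small as we wish.

For $\kappa=0$ and real $a$, the points $\tilde y_0(a,x)$ with real $x$ form a circle of periodic points. This is property 1. The least period is $\ell$, since the orbits visit $\cK$ once. The tangent to the circle gives the multiplier $1$. By the cone conditions that follow from (A1), this multiplier is simple, one multiplier has modulus greater than $1$, and the others have modulus less than $1$.

Now let $\kappa\neq0$ be very small. The $2n$ points $\tilde y_0(a,j\pi/n)$ are periodic, of least period $\ell$. Each has one real multiplier close to $1$, and no other multiplier on the unit circle. Differentiating \eqref{eq:closing}, we see that $\del_x\tilde y_t$ is a periodic solution of the variational equation with the inhomogeneous term $\pm\delta_{t0}(0,\kappa n,0)$. The uniqueness statement of Lemma~\ref{lemma:linear}, with $Z_0=(0,1,0)$, remains true for the matrices $D\tilde f_a(\tilde y_t)$, because they are $A_t+O(\eps)$ and $\ell\eps\to0$.

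Suppose that $1$ is a multiplier. Then the homogeneous variational equation has a non-zero periodic solution, and by uniqueness its $x$-component at time $0$ is not zero. Subtracting a multiple of it from $\del_x\tilde y_t$ and using uniqueness again, we get $\kappa n=0$. This is a contradiction. So the $2n$ points are hyperbolic for every $a\in\II$, which is property 2.
\end{proof}

\section{Tangencies and sinks along the whole family}\label{sec:sinks}

\begin{proof}[Proof of Proposition~\ref{prop:closing}, property 3]
We use the same systems. Let $y_t=y_t(a,0)$, $0\leq t\leq\ell$, be the orbit given by the almost tangency, where $a\in E_{\rho^*}$. Again $\ell\geq L$ and $\ell^C\eps\to0$ for every $C$. For a small complex number $\mu$ put $f^\mu=\Pi(f+\mu\chi_\cQ Z)$. Near $\cH_r\cup\cP_{4r}$ we have $f^\mu-f=O(|\mu|\ell^{-2})$. The same bound holds for the changes of $\gamma_a$ and $\omega_a$, since they are fixed points of uniform contractions.

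For $|\mu|,|\xi|\leq\ell^{-2}$ we look for an orbit $y_t+e_t$ of $f^\mu_a$ which starts on the local unstable manifold of $f^\mu_a$ and has $u(e_\ell)=\xi$. Apply the second part of Lemma~\ref{lemma:linear}, with $v_t=\del_xy_t(a,0)$. The remainders satisfy $\sum|R_t|=O(|\mu|/\ell+\ell\max|e_t|^2)$. The initial condition expresses $z(e_0)$ as a function of $u(e_0)$ which is $O(|\mu|\ell^{-2})$ at zero and has Lipschitz constant less than $10^{-3}$. So the contraction principle gives a holomorphic solution with $e_t=O(|\xi|+|\mu|/\ell)$.

Let $S(a,\mu,\xi)$ be the value at $y_\ell+e_\ell$ of the function $\Delta_a$ of the family $f^\mu$. At $\mu=\xi=0$, by the choice of $Z$ and by \eqref{eq:nondeg},
\[
|S|,\ |\del_\xi S|<\eps,\qquad|\del_\mu S-1|\leq\tfrac12,\qquad|\del_\xi^2S-2|\leq\tfrac12.
\]
For $|\mu|,|\xi|\leq\ell^{-2}/2$, the derivatives of $S$ up to order three are at most $\ell^C$. Thus the Jacobian matrix of $(S,\del_\xi S)$ in $(\mu,\xi)$ has, at the origin, an inverse of norm at most $\ell^C$. By the implicit function theorem, the equations $S=\del_\xi S=0$ have a non-degenerate solution
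\[
\mu_0(a),\ \xi_0(a)=O(\ell^C\eps),
\]
holomorphic in $a\in E_{\rho^*}$. At this solution $\del_\xi^2S\neq0$. The function $\psi=\mu_0(a)\chi_\cQ$ is $O(\ell^{C}\eps)$ on $\cO^+(\rho)$, with a larger $C$. It produces a quadratic homoclinic tangency at every $a\in\II$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}, property 4]
Keep the previous construction fixed, and let $G=(f^\mu_a)^{\ell+1}$ near the first point of the orbit of tangency. This point has the form $(\bar u,\gamma_a(\bar u))$, and we now use $\bar u$ in place of $\xi$ as a variable of $S$. We look for an orbit which follows $G$, then makes $n$ steps near the saddle, and closes up. In the notation of (A2) for $f^\mu$, the equation is
\begin{equation}\label{eq:sink}
G(\bar u,W_n(\bar u,z))-(U_n(\bar u,z),z)=0.
\end{equation}
As $n\to\infty$, $W_n\to\gamma_a(\bar u)$ and $U_n\to\omega_a(z)$ on a fixed complex neighborhood of the point that we consider, uniformly in $a$ and in $\mu$ near $\mu_0(a)$. So the $z$-component of \eqref{eq:sink} can be solved for $z$. The $u$-component then becomes an equation $S_n(a,\mu,\bar u)=0$, where $S_n\to S$ uniformly. For large $n$ and small real $\kappa$, the system
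\[
S_n=0,\qquad\del_{\bar u}S_n=\kappa
\]
has a solution $\mu(a),\bar u(a)$ which is holomorphic on $E_\rho$ and as close as we wish to the previous one. Take $\psi=\mu(a)\chi_\cQ$. For each $a\in\II$ we obtain a periodic orbit. Its least period is $n+\ell+1$, since it visits $\cQ$ once.

Let $A$ be the derivative of the return map at the point $(U_n,z)$. The left-hand side of \eqref{eq:sink} is the difference of the return map and the identity, composed with the local diffeomorphism $(\bar u,z)\mapsto(U_n,z)$. Eliminating $z$ in its Jacobian determinant, we get
\[
\det(I-A)=b(a,\kappa)\,\kappa,
\]
where $b$ is real, continuous and nowhere zero. Since $\II$ is connected, $b$ has constant sign. By (A2), the product of any two multipliers is $O(2^{-n})$. So for $\kappa=0$ one multiplier equals $1$ and the others are $O(2^{-n})$. For a small $\kappa$ of the same sign as $b$, the first multiplier is slightly less than $1$. The orbit is then a sink for every $a\in\II$.
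\end{proof}

\section{Robustness of controllability and an example}\label{sec:example}

It remains to prove Proposition~\ref{prop:open}.

\begin{proof}[Proof that $\cW$ is open]
Let $f\in\cW\cap\cA(\Omega)$ be $\rho$-controllable for some $r$. The neighborhood $\Omega$ may be much thinner than $\cO(r,\rho)$. Take $r_1\leq\rho$ so small that $\cO(r_1,r_1)\subset\Omega$.

The coordinates of the points of the strands have imaginary parts at most $r$ on $D_\rho$, and they are real at real points. By the Borel--Carath\'eodory inequality, their derivatives on $D_{\rho/2}$ are bounded by a constant which does not depend on the system. So their imaginary parts are $O(\rho_1)$ on $D_{2\rho_1}$. The same applies to the last point of $\sT(a,0)$ as a function of $a$. Fix $\rho_1<r_1/4$ so small that these imaginary parts are less than $r_1/2$. Then all the systems with $2/L<r_1/2$ restrict to $(2\rho_1,\eps)$-systems for $r_1$.

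Hence $f$ is $\rho_1$-controllable for $r_1$. By the third part of Corollary~\ref{cor:systems}, so is every family which is close to $f$ in $\cA(\Omega)$.
\end{proof}

\begin{proof}[Proof that $\cW$ is non-empty]
We first extend the model to $M$. On $\cH\cup\cK$, the map $F_0$ is the product of the identity of the circle and an orientation-preserving embedding of disjoint boxes in the $(u,s)$-space. This space has dimension at least $2$, so the embedding extends to a compactly supported diffeomorphism of $(0,200)\times(-2,2)^{d-2}$. Take its product with the identity, and extend it by the identity to $M$. The complement of $F_0(\cH\cup\cK)$ in the chart is connected, and the prescribed maps on the cells $\cP$ and $\cQ$ preserve orientation. So by the disc theorem we can modify the diffeomorphism to agree with $F_0$ on these cells too.

Next take a smooth vector field, depending on $a$, which equals $v^i\del_x$ near $H_i$ and vanishes near the other boxes. Precompose $F_0$ with its time-$\lambda$ map. This gives a smooth extension of $F_\lambda$, which is analytic in $(\lambda,a,y)$ near the boxes.

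Extend it to a compactly supported smooth map of $(\lambda,a,y)\in\RR^{1+k+N}$, take the Gaussian means \eqref{eq:gauss} in all these variables, and apply $\Pi$. The means converge in $C^1$ at real points. They also converge uniformly on a complex neighborhood of any compact set near which the original map is analytic; this follows by shifting the contour of integration, as in the proof of \cite[Proposition 9.1.2]{H}. Hence there is $r\leq r_0$, {\it independent of small $\lambda$}, such that $F_\lambda$ is the uniform limit of elements of $\cF$ on a neighborhood of $\cO(r,r)$.

Put $\rho^*=r/4$. Fix $\eps$ so small that the first part of Corollary~\ref{cor:systems} applies with $\rho=\rho^*/2$, and that $1/L$ is much smaller than $r$ and $\theta$. The definition of a system involves only the restriction of the family to $\cO(r,r)$. We saw in the proof of that corollary that a system persists under small perturbations on this set. So it suffices to find a $(\rho^*,\eps)$-system for $F_\lambda$ with some small $\lambda>0$.

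The map $F_\lambda$ is adapted for small $\lambda$. Let $(\hat u,0)$ be the fixed point of the $(u,s)$-map on $H_0$, and put $\sigma(a,x)=(\hat u,x,0)$. Since $F_\lambda$ is a skew product on $\cH\cup\cK$, a strand is determined by an itinerary, an initial value of $s$ and a final value of $u$. Let $n$ be large.

Each $v\in V_5$ with $\|v\|_1\leq\tau$ is a combination of the $v^i$ with non-negative coefficients of size $O(\tau)$. By the convergence of Euler's method, for small $\lambda$ the map $e^v$ is within $\eps/2$ of a composition of $O(\tau/\lambda)$ maps $e^{\lambda v^i}$, uniformly in $v$. The partial compositions are $O(\tau)$-close to the identity in the $C^1$-norm. Place $n$ visits to $H_0$ before and after the corresponding itinerary, start with $s=0$, and finish with $u=\hat u$. This gives the generating gates.

The itinerary $H_0^n,H_*,\cK,H_0^n$, with the same boundary values, gives the marked gate. For the almost tangency take the itinerary $H_0^{2n}$, start with $s=s^P$, finish with $u=u^Q$, and put $t_*=n$. Here $\gamma_a=(0,s^P)$ and $\Delta_a=x+(u-u^Q)^2$, so the tangency at $x=0$ is exact. For large $n$ all the conditions on the lengths and on the closeness to $\sigma$ are satisfied.
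\end{proof}

\end{document}
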